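\documentclass{amsart}

\usepackage{amssymb,mathtools,mathrsfs,enumitem,hyperref}
\hypersetup{colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathscr{M}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\oQ}{\overline{\mathbb{Q}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ophi}{\overline{\varphi}}
\newcommand{\SL}{\operatorname{SL}}
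\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Markoff triples and Jacobi sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2025, Martin proved that the Vieta involutions act transitively on the solutions in $\bF_p^3$ of $x^2+y^2+z^2=xyz+\kappa$, apart from an explicit list of small orbits, provided $\kappa\neq4$ and $24{,}504{,}480\nmid p^2-1$. His proof ends with a machine computation. We give a short proof that needs no computer and no condition on $p$. The absolute Galois group of a cyclotomic field acts on the solutions by way of the Tate curve. It preserves every Vieta orbit, and it rotates each conic $x=\alpha$ by a quotient of two Jacobi sums. With a few exceptions, these rotations are transitive on the conic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of Results}
We prove the following theorem, in which $\varphi$ is either root of $\varphi^2=\varphi+1$.

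\begin{theorem}\label{thm:main}
Let $p$ be any prime and let $\kappa\in\bF_p\setminus\{4\}$. Let $\Gamma$ be the group generated by the Vieta involutions
\[\sigma_x:x\mapsto yz-x,\qquad\sigma_y:y\mapsto xz-y,\qquad\sigma_z:z\mapsto xy-z,\]
each of which fixes the other two coordinates. Call a solution in $\bF_p^3$ of
\begin{equation}\label{eq:markoff}x^2+y^2+z^2=xyz+\kappa\end{equation}
\emph{exceptional} if, after a coordinate permutation, it lies in the $\Gamma$-orbit of
\begin{enumerate}
\item $(\sqrt\kappa,0,0)$,
\item $(1,1,1)$, where $\kappa=2$,
\item $(1,0,\varphi)$, where $\kappa=2+\varphi$, or
\item $(1,0,\sqrt2)$ or $(\varphi,1,1)$, where $\kappa=3$.
\end{enumerate}
Then all nonexceptional solutions lie in one $\Gamma$-orbit. Such solutions exist if $p\geq13$.
\end{theorem}

For $24{,}504{,}480\nmid p^2-1$ this is the main theorem of Martin \cite[Theorem~1.1]{Mar25b}. (For a few small primes, such as $p=3$, every solution is exceptional, so the remaining orbit can be empty.) Theorem~\ref{thm:main} gives the $Q$-Classification Conjecture of McCullough and Wanderley \cite{MW13} over prime fields. Martin showed that this conjecture implies their conjectures on Nielsen equivalence \cite[Theorem~1.5]{Mar25b}; we neither use nor reprove that implication. The case $\kappa=0$ is Baragar's conjecture \cite{Bar91}.

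Apart from standard facts on traces, \'etale fundamental groups and \'etale cohomology, the proof quotes three results. They are the Galois action on the fundamental group of the Tate curve (Theorem~\ref{thm:tate}), Weil's theorem on Jacobi sums (Theorem~\ref{thm:weil}), and Hasse's bound. None of them concerns Markoff orbits.

\subsection{Background}
Two methods have been used on this problem. The first is due to Bourgain, Gamburd, and Sarnak \cite{BGS26}, who showed for $\kappa=0$ that one orbit contains all but $O_\varepsilon(p^\varepsilon)$ solutions. Chen proved that the nonzero orbits have size divisible by $p$ (\cite{Che24}; see also \cite{Mar25a}), which gives transitivity for large $p$. For general $\kappa$, the first step was carried out by Kingsbury-Neuschotz \cite{KN26}, and Chen \cite{Che26} obtained a lower bound on orbit sizes from stable reduction. Jiang \cite{Jia26} made the resulting threshold for $p$ explicit.

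The second method is Martin's \cite{Mar25b}. It produces polynomials whose sums over all orbits vanish and checks by computer that they have sufficient rank. Jabara \cite{Jab26} combined refinements of both methods with further computation to treat every prime when $\kappa=0$.

Our argument uses more algebraic geometry than Martin's, but it is much shorter. It has no rank calculation, no estimates on multiplicative orders, and no stable reduction. Several of its ideas are borrowed.
\begin{itemize}[leftmargin=2em]
\item The degree reduction in Lemma~\ref{lem:vanish} is Martin's algorithm $\Phi$.
\item The closest geometric argument is in \cite{Che26}. Chen degenerates a cover of an elliptic curve to a three-point cover and, building on work of Bouw and Wewers, chooses a place above $p$ where that cover has bad reduction. We use the same degeneration, and Lemma~\ref{lem:place} plays the part of his choice of place.
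\item The sheaf in Proposition~\ref{prop:euler} is Euler's hypergeometric integral, as in Katz's middle convolution \cite{Kat96}. Our quotient of Jacobi sums is an arithmetic analog of the gamma factors in Jimbo's formula for Painlev\'e~VI \cite{Jim82}.
\item Joining conics through a common neighbor, as in Section~\ref{sec:connect}, follows \cite{BGS26}.
\end{itemize}
What appears to be new is the use of Galois conjugation to connect the points of a conic.

\section{Overview of the proof}

\subsection{The main definitions}
If $p=2$, the solutions are the permutations of $(1,0,0)$. If $p=3$, the only solution for $\kappa=0$ is the origin, and the sixteen solutions for $\kappa=2$ form the orbit of $(1,1,1)$. So we fix $p\geq5$ and $\kappa\neq4$ from now on.

\begin{notation}
Write $\cM$ for the set of solutions of \eqref{eq:markoff} in $\bF_p^3$, and $\cM_\alpha$ for the \emph{fiber} $x=\alpha$. An \emph{orbit} is a $\Gamma$-orbit in $\cM$. The group $S_3$ of coordinate permutations normalizes $\Gamma$, so it permutes the orbits. Put $k=\bF_{p^2}$ and $\ophi=1-\varphi$.
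\end{notation}

\begin{definition}
Set
\[\Sigma=\begin{cases}\{1\}&\kappa=2,\\ \{1,\varphi^2\}&\kappa=2+\varphi,\\ \{1,2,\varphi^2,\ophi^2\}&\kappa=3,\\ \emptyset&\text{otherwise.}\end{cases}\]
An element $\alpha\in\bF_p$ is \emph{regular} if $\alpha=\pm2$ or $\alpha^2\notin\Sigma\cup\{0,\kappa\}$.
\end{definition}

We recall the usual coordinates on a fiber. Suppose $\alpha^2\neq4,\kappa$, and write $\alpha=\zeta+\zeta^{-1}$ with $\zeta\in k^\times$. The substitution
\begin{equation}\label{eq:coords}y=v+v',\qquad z=\zeta v+\zeta^{-1}v'\end{equation}
turns \eqref{eq:markoff} into $vv'=(\alpha^2-\kappa)/(\alpha^2-4)$. If $\zeta\in\bF_p$, then $y,z\in\bF_p$ means $v,v'\in\bF_p$, and we put $C_\alpha=\bF_p^\times$. Otherwise $\zeta^p=\zeta^{-1}$, the condition is $v\in k$ and $v'=v^p$, and we put $C_\alpha=\{c\in k:c^{p+1}=1\}$. In both cases $\cM_\alpha$ is nonempty, and $C_\alpha$ acts simply transitively on it by
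\begin{equation}\label{eq:rotate}(v,v')\mapsto(cv,c^{-1}v').\end{equation}
In particular $|\cM_\alpha|\geq p-1$.

\subsection{Proof strategy}
The main step is the following.

\begin{theorem}\label{thm:fiber}
If $\alpha$ is regular, then any two points of $\cM_\alpha$ lie in the same orbit.
\end{theorem}

The element $\sigma_z\sigma_y$ acts on $\cM_\alpha$ by \eqref{eq:rotate} with $c=\zeta^2$. This is of little use when $\zeta$ has small order, so we look outside $\Gamma$ for the other rotations. Points of $\cM$ are local systems on a punctured torus. If that torus is the Tate curve, a Galois group $G$ acts on them. The steps are as follows.
\begin{enumerate}[leftmargin=6em]
\item[Section \ref{sec:sums}:] A permutation of $\cM$ that preserves $x$ and permutes the orbits compatibly with $S_3$ fixes every orbit.
\item[Section \ref{sec:galois}:] The group $G$ acts by such permutations.
\item[Section \ref{sec:jacobi}:] On a regular fiber with $\alpha\neq\pm2$, it realizes every rotation \eqref{eq:rotate}.
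\item[Section \ref{sec:connect}:] The regular fibers all lie in the same orbit, and an orbit with no regular coordinate is exceptional.
\end{enumerate}

\section{Sums over orbits}\label{sec:sums}

\begin{lemma}\label{lem:vanish}
A function $h:\cM\to\bF_p$ is zero if either
\begin{enumerate}
\item $h$ changes sign under each Vieta involution, or
\item $h$ is $\Gamma$-invariant and sums to zero over every subset of $\cM$ obtained by fixing one coordinate.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $I(f)=\sum_{\cM}hf$. Every function on $\cM$ is a polynomial, so it is enough to show that $I$ kills every monomial. We use induction on the degree. If the monomial is divisible by $xyz$, then \eqref{eq:markoff} lowers its degree. By symmetry we are left with $y^iz^j$.

In case (1), applying $\sigma_x$ gives $I(y^iz^j)=-I(y^iz^j)$. In case (2), the hypothesis gives $I(y^iz^j)=0$ if $i=0$ or $j=0$. If $i,j\geq1$, then $yz=x+x\circ\sigma_x$ gives $I(y^iz^j)=2I(xy^{i-1}z^{j-1})$, and the degree has dropped.
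\end{proof}

\begin{corollary}\label{cor:even}
The group $\Gamma^+=\langle\sigma_z\sigma_y,\sigma_z\sigma_x\rangle$ has the same orbits as $\Gamma$.
\end{corollary}

\begin{proof}
The group $\Gamma^+$ consists of the words of even length. If an orbit splits under $\Gamma^+$, it splits into two halves that each Vieta involution exchanges. The difference of their indicator functions contradicts Lemma~\ref{lem:vanish}(1).
\end{proof}

\begin{corollary}\label{cor:rigid}
Let $\gamma$ be a permutation of $\cM$ that preserves first coordinates and sends orbits to orbits. Suppose $\gamma\pi\cO=\pi\gamma\cO$ for every orbit $\cO$ and every $\pi\in S_3$. Then $\gamma\cO=\cO$ for every orbit $\cO$.
\end{corollary}

\begin{proof}
Let $H$ be the stabilizer of $\cO$ in $S_3$. The function $h=\sum_\pi\operatorname{sgn}(\pi)\mathbf 1_{\pi\cO}$ changes sign under each transposition, so it vanishes by Lemma~\ref{lem:vanish}(2). If $H$ contained no transposition, $h$ would equal $1$ or $3$ on $\cO$. Hence $H$ contains a transposition, and so $H$ is its own normalizer in $S_3$.

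Let $S=\bigcup_\pi\pi\cO$. The sets $S$ and $\gamma S$ are invariant under $\Gamma$ and $S_3$, and they meet each $\cM_\alpha$ in the same number of points. Lemma~\ref{lem:vanish}(2), applied to $\mathbf 1_S-\mathbf 1_{\gamma S}$, gives $\gamma S=S$. Thus $\gamma\cO=\pi\cO$ for some $\pi$. The stabilizers of the two sides are $H$ and $\pi H\pi^{-1}$, so $\pi\in H$.
\end{proof}

\section{The Galois action on $\cM$}\label{sec:galois}

\begin{notation}
Let $m=p^2-1$, $K=\bQ(e^{2\pi i/m})$, and $G=\operatorname{Gal}(\oQ/K)$, with $\oQ\subset\bC$. Fix a prime $\fp$ of $K$ above $p$ and identify its residue field with $k$. The reduction $g$ of $e^{2\pi i/m}$ generates $k^\times$.
\end{notation}

A \emph{local system} is a locally constant \'etale sheaf of finite-dimensional $k$-vector spaces. Over an algebraically closed field of characteristic $0$, Riemann's existence theorem lets us describe it by its topological monodromy. Galois conjugation acts on the base of a local system and not on the coefficient field $k$.

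We use the classical facts on traces in the following form \cite{Mac69}, \cite[\S5.2]{Che24}. Every $(x,y,z)\in k^3$ equals $(\tr A,\tr B,\tr AB)$ for some $A,B\in\SL_2(k)$. The trace of any word in $A$ and $B$ is an integer polynomial in $x,y,z$, and
\[\tr ABA^{-1}B^{-1}=x^2+y^2+z^2-xyz-2.\]
If this trace is not $2$, the triple determines $(A,B)$ up to conjugation in $\GL_2(k)$. So $\cM$ is the set of isomorphism classes of rank two local systems on a once-punctured torus that have trivial determinant, all traces in $\bF_p$, and trace $\kappa-2$ around the puncture.

Let $E^\circ$ be the Tate curve $\mathbb G_m/q^{\bZ}$, minus its origin, over the field of Puiseux series in $q$ with coefficients in $\oQ$. The group $G$ acts on the coefficients of these series. Since the curve is defined over $\bQ((q))$, the group $G$ permutes the isomorphism classes of local systems on $E^\circ$.

Let $U=\bP^1\setminus\{0,1,\infty\}$, with coordinate $w$. For a local system $V$ on $U_{\oQ}$, let $V_0$ and $V_\infty$ be its stalks at the tangential base points given by Puiseux series in $w$ and in $1/w$ \cite[\S15]{Del89}. Topologically, these are the stalks at small and at large positive $w$. On either stalk, write $T$ for the monodromy along the circle $|w|=\text{constant}$, taken counterclockwise in the $w$-plane.

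For small $q>0$, cutting the punctured torus $(\bC^\times/q^{\bZ})\setminus\{1\}$ along $|w|=q^{1/2}$ leaves a copy of $U(\bC)$. A local system on the punctured torus is therefore a pair $(V,\iota)$, where $\iota:V_0\to V_\infty$ is an isomorphism commuting with $T$. This description respects the Galois action.

\begin{theorem}[Ihara--Nakamura \cite{IN97}, Nakamura \cite{Nak99}]\label{thm:tate}
Local systems on $E^\circ$ correspond to pairs $(V,\iota)$ as above. An element $\gamma\in G$ sends $(V,\iota)$ to the conjugate pair $({}^\gamma V,{}^\gamma\iota)$. In particular, if $V$ comes from a local system on $U_K$, so that $G$ acts linearly on $V_0$ and $V_\infty$, then $\gamma$ sends $(V,\iota)$ to $(V,\gamma\iota\gamma^{-1})$.
\end{theorem}

This is the van Kampen theorem for the Tate curve, which the references phrase in terms of fundamental groups. The correspondence can be described as follows. The fiber of the Tate curve at $q=0$ is $\bP^1$ with $0$ and $\infty$ identified, and the local equation at the node is $ww'=q$. By Abhyankar's lemma and purity, a local system on $E^\circ$ extends across $U$ once a suitable $q^{1/n}$ is adjoined. Its restriction to $U$ is $V$. Near the node it becomes constant once $w^{1/n}$ and $w'^{1/n}$ are adjoined, and its sections there identify $V_0$ with $V_\infty$. Each step commutes with the action of $G$ on coefficients.

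To read off the triple of $(V,\iota)$, identify $V_\infty$ with $V_0$ along the positive real axis, passing just above $w=1$. Take $A=T|_{V_0}$ and $B=\iota$. Then $T|_{V_\infty}=BAB^{-1}$. So $V$ is given by the pair $(A,BA^{-1}B^{-1})$, whose trace triple is $(x,x,\kappa-2)$.

\begin{proposition}\label{prop:stable}
The group $G$ acts on $\cM$, and it preserves every fiber and every orbit.
\end{proposition}

\begin{proof}
Conjugating a local system by $\gamma$ does not change its monodromy group. Up to conjugacy, it raises each local monodromy of $V$ to a power given by the cyclotomic character. That power is $1$ modulo $m$, and the eigenvalues of the local monodromies lie in $k^\times$. So $x$ and $\kappa$ are unchanged, and $G$ acts on each $\cM_\alpha$.

The fundamental group of the moduli stack of elliptic curves over $K$, based at the Tate curve, is $\widehat{\SL_2(\bZ)}\rtimes G$. It acts on $\pi_1(E^\circ)$ by outer automorphisms, with $G$ acting as above and $\SL_2(\bZ)$ acting as the mapping class group (see \cite{Oda97} and \cite[\S2.5]{Che24}). Hence it acts on $\cM$.

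The group $\SL_2(\bZ)$ is generated by the twists $(A,B)\mapsto(A,AB)$ and $(A,B)\mapsto(AB,B)$, which send $(x,y,z)$ to
\[(x,z,xz-y)\qquad\text{and}\qquad(z,y,yz-x).\]
They act on the set of orbits as two transpositions in $S_3$, and their squares are $\sigma_z\sigma_y$ and $\sigma_z\sigma_x$. The kernel $N$ of $\widehat{\SL_2(\bZ)}\to\SL_2(\bF_2)$ is topologically generated by these squares and by $-I:(A,B)\mapsto(A^{-1},B^{-1})$, which acts trivially on $\cM$. By Corollary~\ref{cor:even}, the $N$-orbits are the $\Gamma$-orbits.

The map to $\SL_2(\bF_2)$ is the action on $2$-torsion points. It extends to the semidirect product, and it is trivial on $G$ because $G$ fixes the points $\pm1,\pm q^{1/2}$. Thus $\gamma\tau\gamma^{-1}\in\tau N$ for all $\gamma\in G$ and $\tau\in\widehat{\SL_2(\bZ)}$. Taking $\tau\in N$ shows that $\gamma$ permutes the orbits. Taking $\tau$ to be either twist shows that this permutation commutes with $S_3$. Now apply Corollary~\ref{cor:rigid}.
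\end{proof}

\section{The Galois action on $\cM_\alpha$}\label{sec:jacobi}

Fix a regular $\alpha\neq\pm2$, and write
\[\alpha=\zeta+\zeta^{-1},\qquad\kappa-2=\lambda+\lambda^{-1},\qquad\zeta=g^a,\qquad\lambda=g^b.\]
The conditions $\alpha^2\neq4$, $\kappa\neq4$, and $\alpha^2\neq\kappa$ say that
\begin{equation}\label{eq:nonzero}2a,\quad b,\quad2a+b,\quad2a-b\quad\text{are nonzero modulo }m.\end{equation}

\subsection{A hypergeometric local system}

\begin{notation}
If $f$ is an invertible function on a $K$-variety, let $[f]$ be the rank one local system with character $\gamma\mapsto\gamma(f^{1/m})/f^{1/m}\bmod\fp$. Its monodromy along a loop is $g^n$, where $n$ is the winding number of $f$. We write tensor products as products. Put
\begin{align*}
L_0&=H^1_c\big(\bA^1_{\oQ}\setminus\{0,1\},\,[s]^{-2a}[1-s]^{2a-b}\big),\\
L_\infty&=H^1_c\big(\bA^1_{\oQ}\setminus\{0,1\},\,[s]^{-2a-b}[1-s]^{2a}[-1]^b\big).
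\end{align*}
The coefficient systems are geometrically nontrivial and the curve has Euler characteristic $-1$, so both spaces are lines. Let $\psi:G\to k^\times$ be the character of $L_\infty$ divided by that of $L_0$.
\end{notation}

\begin{proposition}\label{prop:euler}
There is a rank two local system $V$ on $U_K$ such that
\begin{enumerate}
\item $T$ has eigenvalues $\zeta^{\pm1}$ on both $V_0$ and $V_\infty$, and the monodromy around $w=1$ has eigenvalues $\lambda^{\pm1}$;
\item the $\zeta$-eigenlines of $T$ in $V_0$ and $V_\infty$ are $G$-stable and isomorphic to $L_0$ and $L_\infty$, respectively.
\end{enumerate}
\end{proposition}

\begin{proof}
On the surface $s(1-s)(s-u)\neq0$, consider
\[\cL=[s]^{-2a-b}[1-s]^{2a-b}[s-u]^b.\]
Let $\cF=R^1\mathrm{pr}_!\,\cL$, where $\mathrm{pr}$ is the projection to the $u$-line. This is a constructible sheaf on $\bA^1_K$. By proper base change, its stalks at $u=0$ and $u=1$ are $L_0$ and $L_\infty$.

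We compute its monodromy over $\bC$. By Poincar\'e duality,
\[\cF_u=H^1_c(\bC\setminus\{0,1,u\},\cL)=H_1(\bC\setminus\{0,1,u\},\cL).\]
Over $u\neq0,1$ the projection is a fiber bundle. By \eqref{eq:nonzero}, $\cL$ has nontrivial monodromy around each of the four punctures $s=0,1,u,\infty$. So $\cF$ is a local system of rank two there. If an open disc in $\bP^1$ contains exactly two of the punctures, then $H_1$ of that twice-punctured disc is a line. This line injects into $\cF_u$, because up to homotopy we are including a wedge of two circles in a wedge of three. We use three such discs.

\emph{Small $u$ and the disc $|s|>\frac12$.} Here $1-u/s$ has a single-valued $m$th root, so $\cL$ does not depend on $u$. We obtain a constant line in $\cF$ near $u=0$, and at $u=0$ it is the whole stalk. Thus the specialization map from $L_0$ to a nearby stalk is injective, and its image is fixed by the monodromy.

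\emph{Small $u$ and the disc $|s|<2|u|$.} Substituting $s=us'$ turns $\cL$ into $[u]^{-2a}$ times a local system in $s'$ alone. So the other eigenvalue around $u=0$ is $\zeta^{-2}$.

The symmetry $(s,u,a)\mapsto(1-s,1-u,-a)$ now shows that the eigenvalues around $u=1$ are $1$ and $\zeta^2$, and that the fixed line there is the image of $L_\infty$.

\emph{Large $u$ and the disc $|s|<2$.} Here $\cL$ is $[u]^b$ times a local system in $s$ alone. So $\lambda$ is an eigenvalue along a large circle. The determinant along that circle is $\zeta^{-2}\zeta^2=1$, so the other eigenvalue is $\lambda^{-1}$.

Put $u=w/(w-1)$, so that $w=0,\infty,1$ correspond to $u=0,1,\infty$, and let $V=\cF\otimes[w]^a$. A small counterclockwise circle in $w$ goes counterclockwise around $u=0$, and a large one goes clockwise around $u=1$. Along both, $\cF$ has eigenvalues $1$ and $\zeta^{-2}$, while $[w]^a$ has monodromy $\zeta$. This proves (1). Specialization maps are $G$-equivariant, and $G$ acts trivially on both tangential stalks of $[w]$ because it fixes $w^{1/m}$. This proves (2).
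\end{proof}

\begin{corollary}\label{cor:rotate}
Each $\gamma\in G$ acts on $\cM_\alpha$ by \eqref{eq:rotate} with $c=\psi(\gamma)$.
\end{corollary}

\begin{proof}
Every point of $\cM_\alpha$ restricts to a local system on $U_{\oQ}$ with trivial determinant and trace triple $(\alpha,\alpha,\kappa-2)$. The commutator trace of this triple is $2+(\kappa-4)(\kappa-\alpha^2)\neq2$, so there is only one such local system. It must be the $V$ of Proposition~\ref{prop:euler}. Our point is therefore a pair $(V,\iota)$.

By Theorem~\ref{thm:tate}, $\gamma$ replaces $(A,B)$ with $(A,BD)$, where $D=\iota^{-1}\gamma\iota\gamma^{-1}$. Both gluing maps commute with $T$, so $D$ commutes with $A$. Since $\iota$ matches the two $\zeta$-eigenlines, $D$ acts by $\psi(\gamma)$ on the $\zeta$-eigenline of $A$. Also $\det D=1$, because the new pair again defines a point of $\cM$. So in a basis where $A=\operatorname{diag}(\zeta,\zeta^{-1})$ we have $D=\operatorname{diag}(\psi(\gamma),\psi(\gamma)^{-1})$. By \eqref{eq:coords}, the diagonal entries of $B$ in this basis are $v$ and $v'$.
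\end{proof}

\subsection{The image of $\psi$}
The set $\Sigma$ comes from the next lemma. It is a special case of Schwarz's list, and we prove it by averaging conjugates as in \cite{Sie45}.

\begin{lemma}\label{lem:place}
There is an integer $j$ prime to $m$ with $\cos(2\pi jb/m)<\cos(4\pi ja/m)$.
\end{lemma}

\begin{proof}
The algebraic integers
\[\xi_1=2+2\cos\tfrac{4\pi a}m,\qquad\xi_2=2\cos\tfrac{2\pi b}m-2\cos\tfrac{4\pi a}m,\qquad\xi_3=2-2\cos\tfrac{2\pi b}m\]
have sum $4$. Modulo $\fp$ they are $\alpha^2$, $\kappa-\alpha^2$, and $4-\kappa$, so none is zero. If the lemma fails, all three are totally positive, and hence all their conjugates lie in $(0,4)$.

By Kronecker's theorem, each $\xi_i$ then has the form $2+\omega+\omega^{-1}$ for a root of unity $\omega$ of some order $n\geq3$. The mean of its conjugates is $2+2\mu(n)/\phi(n)$, where $\mu$ and $\phi$ are the M\"obius and Euler functions. This mean is $1$ if $n=3$, is $\frac32$ if $n=5$, and exceeds $\frac32$ otherwise. The three means add up to $4$, so some $\xi_i$ has $n=3$ and equals $1$. One of the other two has mean at most $\frac32$, so it equals $1$ or $\frac12(3\pm\sqrt5)$. Therefore $(\alpha^2,\kappa-\alpha^2,4-\kappa)$ is a permutation of $(1,1,2)$ or of $(1,\varphi^2,\ophi^2)$. As $4-\ophi^2=2+\varphi$, every case gives $\alpha^2\in\Sigma$, a contradiction.
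\end{proof}

For a prime $\fl\nmid m$ of $K$, let $\chi_\fl$ be the $m$th power residue character, and put
\[J_{c,d}(\fl)=-\sum_{\substack{s\bmod\fl\\s\neq0,1}}\chi_\fl(s)^{-c}\chi_\fl(1-s)^{-d}.\]
Extend $J_{c,d}$ multiplicatively to ideals prime to $m$. Let $\rho_j$ be the automorphism of $K$ that raises $m$th roots of unity to the power $j$, and let $\langle\cdot\rangle$ denote the fractional part.

\begin{theorem}[Weil \cite{Wei52}]\label{thm:weil}
Suppose $c$, $d$, and $c+d$ are nonzero modulo $m$. If $\theta$ is an integer of $K$ with $\theta\equiv1\bmod m^2$, then
\[J_{c,d}((\theta))=\prod_{j\in(\bZ/m)^\times}\rho_j^{-1}(\theta)^{\langle jc/m\rangle+\langle jd/m\rangle-\langle j(c+d)/m\rangle}.\]
\end{theorem}

Weil's normalization differs from ours by a power of the character $\fl\mapsto\chi_\fl(-1)$. On $(\theta)$ that character takes the value $(-1)^{(\mathrm N\theta-1)/m}=1$, so it can be ignored.

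\begin{proposition}\label{prop:image}
The image of $\psi$ contains $C_\alpha$.
\end{proposition}

\begin{proof}
By the Grothendieck--Lefschetz trace formula \cite[Rapport; Sommes trig., \S4]{Del77}, for all but finitely many $\fl$ the value of $\psi$ on a geometric Frobenius element at $\fl$ is
\[\chi_\fl(-1)^b\,J_{-2a-b,\,2a}(\fl)\big/J_{-2a,\,2a-b}(\fl)\bmod\fp.\]
Let $\theta\equiv1\bmod m^2$ be prime to $p$ and to the excluded primes. Multiply these values over the prime factorization of $(\theta)$. By \eqref{eq:nonzero} and Theorem~\ref{thm:weil}, the image of $\psi$ contains
\begin{equation}\label{eq:value}\prod_j\rho_j^{-1}(\theta)^{\varepsilon_j}\bmod\fp,\end{equation}
where, with $X=\langle2ja/m\rangle$ and $Y=\langle jb/m\rangle$,
\[\varepsilon_j=\langle-X-Y\rangle+\langle X\rangle-\langle-X\rangle-\langle X-Y\rangle=\mathbf 1_{Y>1-X}-\mathbf 1_{Y>X}.\]
Here $X,Y\in(0,1)$ and $Y\neq X,1-X$. The last expression is unchanged by $Y\mapsto1-Y$ and negated by $X\mapsto1-X$. Since $\lambda^p=\lambda^{\pm1}$, it follows that $\varepsilon_{pj}=\varepsilon_j$ if $\zeta^p=\zeta$, and $\varepsilon_{pj}=-\varepsilon_j$ if $\zeta^p=\zeta^{-1}$.

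Take $j$ from Lemma~\ref{lem:place}. Then $Y$ lies between $X$ and $1-X$, so $\varepsilon_j=\pm1$. Let $r\in k^\times$. By the Chinese remainder theorem, we may choose $\theta$ as above with $\rho_j^{-1}(\theta)\equiv r\bmod\fp$ and with $\theta\equiv1$ modulo every prime above $p$ other than $\rho_j(\fp)$. The decomposition group of $\fp$ is $\{\rho_1,\rho_p\}$, so only the indices $j$ and $pj$ contribute to \eqref{eq:value}. Its value is
\[r^{\varepsilon_j+p\varepsilon_{pj}}=\begin{cases}r^{\varepsilon_j(1+p)}&\zeta\in\bF_p,\\r^{\varepsilon_j(1-p)}&\zeta\notin\bF_p.\end{cases}\]
As $r$ runs over $k^\times$, this runs over $C_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fiber}]
If $\alpha\neq\pm2$, then $G$ is transitive on $\cM_\alpha$ by Corollary~\ref{cor:rotate} and Proposition~\ref{prop:image}. It preserves every orbit by Proposition~\ref{prop:stable}, so only one orbit meets $\cM_\alpha$.

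The fiber $\cM_2$ is given by $(z-y)^2=\kappa-4$. If it is nonempty, it consists of two lines $z-y=\pm\delta$ with $\delta\neq0$. The involution $\sigma_y$ exchanges them, and $\sigma_z\sigma_y$ translates $y$ by $\pm2\delta$ along them, so $\cM_2$ lies in one orbit. The map $(x,y,z)\mapsto(-x,-y,z)$ commutes with $\Gamma$ and gives the same conclusion for $\cM_{-2}$.
\end{proof}

\section{Connecting the fibers}\label{sec:connect}

\subsection{Triples with a regular coordinate}
Call $\alpha,\beta\in\bF_p$ \emph{adjacent} if $(\alpha,\beta,z)\in\cM$ for some $z$. Equivalently, the discriminant
\[\Delta_\alpha(\beta)=(\alpha^2-4)(\beta^2-4)+4(\kappa-4)\]
is a square, possibly zero. This relation is symmetric and depends only on $\alpha^2$ and $\beta^2$. It defines a graph whose vertices are the regular $\alpha$ with $\cM_\alpha\neq\emptyset$.

\begin{lemma}\label{lem:graph}
This graph has at most one component.
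\end{lemma}

\begin{proof}
If $\kappa-4$ is a square, the vertex $2$ is adjacent to everything. Assume it is not a square. The vertices are then the $\alpha$ with $\alpha^2\notin\Sigma\cup\{0,4,\kappa\}$. No vertex is adjacent to $\pm2$ or to a square root of $\kappa$, since $\Delta_\alpha(\sqrt\kappa)=(\kappa-4)\alpha^2$. Let $e\leq4$ be the number of elements of $\Sigma$ that are squares in $\bF_p$. Anything adjacent to a vertex is either a vertex or one of the $2e+1$ elements whose square lies in $\Sigma\cup\{0\}$.

Suppose first that $p\geq4e+9$. Since $|\cM_\alpha|\geq p-1$, each vertex is adjacent to at least $\frac12(p-1)\geq2e+4$ elements, and so to at least three vertices. Thus every component contains vertices $\alpha,\alpha'$ with $\alpha^2\neq\alpha'^2$. The roots of $\Delta_\alpha$ satisfy $\beta^2=4(\alpha^2-\kappa)/(\alpha^2-4)$, so the quartic $\Delta_\alpha\Delta_{\alpha'}$ has distinct roots.

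Let $\chi$ be the quadratic character of $\bF_p$, and put $\eta=\chi(\alpha^2-4)$ and $\eta'=\chi(\alpha'^2-4)$. The sums of $\chi(\Delta_\alpha)$ and $\chi(\Delta_{\alpha'})$ over $\bF_p$ are $-\eta$ and $-\eta'$. By Hasse's bound, the sum of $\chi(\Delta_\alpha\Delta_{\alpha'})$ is at most $2\sqrt p-\eta\eta'$. So the number of elements adjacent to neither $\alpha$ nor $\alpha'$ is at most
\[\frac14\sum_{\bF_p}\big(1-\chi(\Delta_\alpha)\big)\big(1-\chi(\Delta_{\alpha'})\big)\leq\frac{p+\eta+\eta'-\eta\eta'+2\sqrt p}4\leq\frac{(\sqrt p+1)^2}4.\]
Every component therefore has at least $p-2e-1-\frac14(\sqrt p+1)^2$ vertices. There are at most $p-2e-3$ vertices in all, as $4\notin\Sigma$ for $p>5$. Two components would give $(\sqrt p-1)^2\leq4e$. Then $\sqrt p<5$ and $p\leq4e+2\sqrt p-1<4e+9$, a contradiction.

Now suppose $p\leq4e+7$. We have $e\leq1$ for $p=13$, and $e\leq2$ unless $\kappa=3$ and $5$ is a square. As $\kappa-4$ is a nonsquare, nine pairs $(p,\kappa)$ remain. The graph is empty for $(5,1)$, $(5,2)$, $(7,2)$, $(7,3)$, and $(11,3)$. In the other four cases it is connected by the solutions shown:
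\[\begin{array}{c|c|c}
(p,\kappa)&\text{vertices up to sign}&\text{solutions}\\\hline
(7,0)&1,3&(3,3,-1)\\
(11,6)&3,5&(3,5,5)\\
(11,10)&4,5&(4,5,5)\\
(19,3)&3,6,7,8,9&(3,9,-6),\ (6,7,8)
\end{array}\qedhere\]
\end{proof}

\begin{proposition}\label{prop:regular}
All triples with a regular coordinate lie in one orbit.
\end{proposition}

\begin{proof}
For a vertex $\alpha$, Theorem~\ref{thm:fiber} gives an orbit $\cO_\alpha\supseteq\cM_\alpha$. It is stable under the transposition of $y$ and $z$. Since $-\alpha$ is another vertex, Lemma~\ref{lem:graph} shows that $\alpha$ is adjacent to some vertex $\beta$. For any such $\beta$, the orbit $\cO_\alpha$ contains a triple with second coordinate $\beta$, and hence all such triples by Theorem~\ref{thm:fiber} and symmetry. So $\cO_\alpha$ is also stable under the transposition of $x$ and $z$, and therefore under $S_3$. It follows that $\cO_\alpha$ contains every triple with a coordinate $\alpha$, and that $\cO_\alpha=\cO_\beta$. By Lemma~\ref{lem:graph}, all the $\cO_\alpha$ coincide.
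\end{proof}

\subsection{The exceptional orbits}
Applying Vieta involutions to the triples in Theorem~\ref{thm:main} yields only the following, up to permutations and double sign changes:
\begin{equation}\label{eq:list}
\begin{array}{ll}
\text{any }\kappa:&(\sqrt\kappa,0,0);\\
\kappa=2:&(1,1,1),\ (1,1,0);\\
\kappa=2+\varphi:&(1,0,\varphi),\ (1,\varphi,\varphi),\ (\varphi,\varphi,\varphi);\\
\kappa=3:&(1,0,\sqrt2),\ (1,\sqrt2,\sqrt2);\\
\kappa=3:&(\varphi,1,1),\ (\ophi,1,1),\ (\varphi,\ophi,-1),\ (\varphi,\ophi,0).
\end{array}
\end{equation}
Each of these orbits contains a triple with a zero coordinate, where Vieta involutions negate the other two coordinates. Double sign changes commute with $\Gamma$, so they preserve each of these orbits. Two coordinates determine a solution up to a Vieta involution. Hence a solution is exceptional as soon as two of its coordinates agree, up to sign, with two coordinates of a triple listed for its $\kappa$.

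\begin{proposition}\label{prop:exceptional}
An orbit in which no regular coordinate occurs is exceptional.
\end{proposition}

\begin{proof}
Suppose the orbit is not exceptional. The square of each of its coordinates lies in $\Sigma\cup\{0,\kappa\}$.

Assume that some triple in it has a coordinate, say $x$, with $x^2=\kappa\neq0$. Writing $x=\zeta+\zeta^{-1}$, equation \eqref{eq:markoff} becomes $(z-\zeta y)(z-\zeta^{-1}y)=0$. We may take $z=\zeta y$, and $y\neq0$ as the triple is not exceptional. Applying $\sigma_y$ and $\sigma_z$ alternately produces every $\zeta^ny$ as a coordinate. So $\zeta^2$ has order at most $|\Sigma|+1$. But $\zeta^2+\zeta^{-2}=\kappa-2$. The order is therefore at least $2$, and it is $4$, $10$, or $6$ when $\kappa$ is $2$, $2+\varphi$, or $3$. (In the middle case $p\neq5$, because $\kappa\neq0$.) This is too large in every case.

So all squares of coordinates lie in $\Sigma\cup\{0\}$. In \eqref{eq:list}, $0$ appears alongside each of these values, so no coordinate is $0$. This disposes of the case $\Sigma=\emptyset$. If $\kappa=2$, we are done because the pair $(1,1)$ appears. If $\kappa=2+\varphi$, the pairs $(1,\varphi)$ and $(\varphi,\varphi)$ appear, so all coordinates are $\pm1$. That forces $\kappa\in\{2,4\}$, which is false.

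Finally let $\kappa=3$. The value $1$ appears alongside each possible value, and the pairs $(\sqrt2,\sqrt2)$ and $(\varphi,\ophi)$ appear. After permuting coordinates and renaming $\varphi$, we therefore have $x^2=y^2=\varphi^2$, while $z$ and $z'=xy-z$ have squares in $\{2,\varphi^2\}$. Now $zz'=x^2+y^2-3=2\varphi-1$, so
\[5=(zz')^2\in\{4,\,2\varphi^2,\,\varphi^4\}=\{4,\,2\varphi+2,\,3\varphi+2\}.\]
Hence $\varphi$ is $\frac32$ or $1$, and neither satisfies $\varphi^2=\varphi+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:exceptional}, every nonexceptional orbit contains a triple with a regular coordinate. By Proposition~\ref{prop:regular}, there is at most one such orbit.

At most $13$ elements of $\bF_p$ have their square in $\Sigma\cup\{0,4,\kappa\}$, and at most $7$ do when $p=13$. So for $p\geq13$ there is an $\alpha$ whose square is not in this set. Its fiber is nonempty, and by \eqref{eq:list} it contains no exceptional triple.
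\end{proof}

\end{document}
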